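\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\cond}{\operatorname{cond}}

\begin{document}

\title{The critical window of the sandpile on $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give each recurrent sandpile on a cube of radius $L$ in $\Z^3$ the weight $y$ per particle. The partition function is a power of $y$ times the Tutte polynomial $T(1,y)$, and $y=1$ is the stationary state. We show that the critical window above $y=1$ has width $L^{-1+o(1)}$. The wave susceptibility is asymptotic to its critical value when $y-1\le L^{-1-\epsilon}$, and is of smaller order when $y-1\ge(\log L)^{10}/L$. This gives an exact three-dimensional critical exponent for the sandpile and for the $q\downarrow0$ limit of the random-cluster model. At the edge of the window, avalanches have the radius exponent $1$ that is predicted for the stationary state.
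\end{abstract}

\maketitle

Let $V=[-L,L]^3\cap\Z^3$, and let $G$ be the multigraph obtained from $\Z^3$ by merging the complement of $V$ into one vertex $s$, the \emph{sink}, and discarding loops. In the abelian sandpile on $G$ \cite{BTW,Dhar}, a site holding at least six particles \emph{topples} by passing one along each of its edges. Particles that reach $s$ disappear. For $y\ge1$, define a probability measure on recurrent configurations by
\[ \nu_y(\eta)=y^{|\eta|}/Z, \]
where $|\eta|$ is the number of particles. Then $\nu_1$ is the stationary state, and $Z$ is a power of $y$ times the Tutte polynomial $T_G(1,y)$ \cite{Merino}. Levine and Peres \cite{LP} related the derivative of this polynomial at $y=1$, and hence the stationary density, to the looping constant of the lattice. We determine how far $y$ can be raised before criticality is lost.

We measure criticality by the size of waves \cite{IKP}. Add a particle at a site $o$ of a recurrent configuration $\eta$. If $o$ is unstable, topple it once, and then topple other sites until they are all stable. No site topples twice, and the set $W_1$ of toppled sites is the first \emph{wave}. While $o$ remains unstable, repeat this to get $W_2,W_3,\dots$. Write $\eta_j$ for the configuration left by $W_j$, and define the \emph{wave susceptibility}
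\[ \chi_L(y)=\frac1{|V|}\sum_{o\in V}\sum_{\eta}\sum_j |W_j|\,\frac{y^{|\eta_j|}}{Z}. \]
At $y=1$ this is the mean number of topplings in an avalanche started at a uniform site, which is of order $L^2$.

The same polynomial governs a second model. Put $v=y-1$, and let $b(A)$ be the dimension of the cycle space of an edge set $A$. The \emph{random connected subgraph} has law
\[ \mu(A)=v^{b(A)}/T_G(1,y) \]
on the connected spanning subgraphs of $G$. It is the limit as $q\downarrow0$ of the random-cluster model with edge parameter $1-1/y$. At $y=1$ it is the uniform spanning tree. The \emph{core} $A^\circ$ of $A$ is the set of edges that lie on cycles of $A$.

Throughout, distances and diameters refer to the sup norm on $\Z^3$. The \emph{clusters} of an edge set are its connected components as a spanning subgraph of $\Z^3$, before the boundary is merged.

\begin{theorem}\label{thm:main}
Let $L\to\infty$, with $y\ge1$ depending on $L$.
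\begin{enumerate}
\item[(i)] If $y-1\le L^{-1-\epsilon}$ for a fixed $\epsilon>0$, then
\[ \chi_L(y)/\chi_L(1)\to1. \]
Moreover, there is $a=a(\epsilon)>0$ such that, with $\mu$-probability tending to $1$, every cluster of the core has diameter at most $L^{1-a}$.
\item[(ii)] If $y-1\ge(\log L)^{10}/L$, then
\[ \chi_L(y)/\chi_L(1)\to0. \]
\end{enumerate}
\end{theorem}

In the language of finite-size scaling, the correlation length exponent is exactly $1$. The next statement shows what this means for whole avalanches.

\begin{proposition}\label{prop:radius}
Let $\pi_y(r)$ be the $\nu_y$-probability that a particle added at the origin causes a toppling at distance at least $r$. For all $y\ge1$ and integers $2\le r\le L$,
\[ 1-\frac1y\ \le\ \pi_y(r)\ \le\ 1-\frac1y+\frac{C\log^2 r}{r}. \]
\end{proposition}

Take $y=1+L^{-1-\epsilon}$, which is inside the window. An avalanche then reaches the boundary with probability between $\frac12L^{-1-\epsilon}$ and $C(\log L)^2/L$. The exponent $1$ is the value predicted for the stationary sandpile \cite{KLGP}.

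This paper does not determine the avalanche exponent at $y=1$ itself. There the known bounds place it between $1$ and $1+\alpha$, where $\alpha\approx0.376$ is the intersection exponent of loop-erased walk \cite{BHJ,LLS}. The revised version of \cite{LLS} lists its value as an open question.

Random connected subgraphs were studied in \cite{GW}; for the physics of the $q\downarrow0$ limit see \cite{JSS}. They do not satisfy the FKG inequality. The other axis of the Tutte plane, $T(x,1)$, describes random forests, which have been analyzed near the spanning tree by a rigorous renormalization group \cite{BCH}. We know of no earlier rigorous determination of a near-critical exponent for $T(1,y)$ in three dimensions.

The exponent can be guessed. Spanning unicycles with a macroscopic cycle should outnumber spanning trees by a factor of order $L$, so long cycles should appear when $vL$ is of order one. The difficulty is that short cycles appear much earlier, so $\mu$ cannot be compared directly with the spanning tree.

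Sections~\ref{sec:waves} and~\ref{sec:core} express $\chi_L$ through the Green function of $G$ with the core contracted. Conditioning on the core is the counterpart of a resampling used for forests by Halberstam and Hutchcroft \cite{HH}. Section~\ref{sec:gauss} proves a Gaussian bound for large waves, which gives part (ii). It combines the conductance martingale of Morris \cite{Morris} with an averaging step in the manner of Feder and Mihail \cite{FM}. Sections~\ref{sec:sparse} and~\ref{sec:long} show that inside the window the cycles are sparse at every scale, which gives part (i). The outside inputs there are the cycle-popping form of Wilson's algorithm \cite{Wilson,GJL} and a spectral gap from the theory of log-concave polynomials \cite{ALOV2}. Standard facts about spanning trees and electrical networks can be found in \cite{LyP}.

\section{Waves}\label{sec:waves}

For a finite multigraph $H$, let $\kappa(H)$ be its number of spanning trees. Write
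\[ T_H=T_H(1,y)=\sum_A v^{b(A)}, \]
where the sum is over connected spanning subgraphs. Both quantities vanish if $H$ is disconnected. Let $g$ be the inverse of the Dirichlet Laplacian on $V$. For nonempty $W\subset V$ put
\[ w(W)=\frac{T_W\,T_{G-W}}{T_G}, \]
where $W$ and $G-W$ denote induced subgraphs.

We use the following facts from \cite{Dhar}; see also \cite{Jarai}.
\begin{itemize}
\item A stable configuration is recurrent if and only if it passes the burning test. Equivalently, there is no \emph{forbidden set}: a nonempty set of sites, each holding fewer particles than its number of neighbors in the set.
\item Additions and topplings never create a forbidden set.
\item Adding a particle at $o$ and stabilizing permutes the recurrent configurations.
\item Under $\nu_1$, the expected number of waves started at $o$ is $g(o,o)$.
\end{itemize}
We also use Merino's theorem \cite{Merino}. If $H$ has $m$ edges not incident to its sink, then $\sum_\sigma y^{|\sigma|}=y^mT_H$, where $\sigma$ ranges over recurrent configurations on $H$.

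The next lemma is the wave correspondence of \cite{IKP}, with the mass recorded.

\begin{lemma}\label{lem:waves}
Let $o\in W\subset V$. The sum of $y^{|\eta_j|}/Z$, over all pairs $(\eta,j)$ whose $j$th wave from $o$ equals $W$, is $w(W)$. Consequently
\begin{equation}\label{eq:chi}
\chi_L(y)=\frac1{|V|}\sum_W|W|^2\,w(W).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be the configuration just before such a wave, so that $\zeta(o)=6$. For $x\in W\setminus\{o\}$, let $\sigma(x)$ be $\zeta(x)$ minus the number of edges from $x$ to the complement of $W$. The order in which $W$ topples shows that $\sigma$ passes the burning test on the graph $W$ with sink $o$.

Let $\tau$ be the restriction of $\zeta$ to $V\setminus W$. These sites remain stable during the wave, so $\tau$ is stable for $G-W$. It has no forbidden set, so it is recurrent on $G-W$.

The triple $(W,\sigma,\tau)$ determines $\zeta$. In turn $\zeta$ determines the rest of the avalanche, and hence the pair $(\eta,j)$. The number of pairs is $\kappa(G)g(o,o)$. By the matrix-tree theorem this equals $\sum_{W\ni o}\kappa(W)\kappa(G-W)$, the number of triples. So the correspondence is a bijection.

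Write $e(U)$ for the number of edges inside $U$, and $e(U,U')$ for the number between $U$ and $U'$. Then
\[ |\eta_j|=|\sigma|+|\tau|+\deg_W(o)+e(W,V\setminus W). \]
By Merino's theorem, $\sum y^{|\sigma|}=y^{e(W)-\deg_W(o)}T_W$ and $\sum y^{|\tau|}=y^{e(V\setminus W)}T_{G-W}$. The total weight is therefore $y^{e(V)}T_WT_{G-W}$, while $Z=y^{e(V)}T_G$.
\end{proof}

\section{Contracting the core}\label{sec:core}

Let $B$ be an edge set that equals its own core. The connected subgraphs with core $B$ are exactly the unions of $B$ with a spanning tree of the contracted graph $G/B$. Hence
\begin{equation}\label{eq:core}
\mu(A^\circ=B)=v^{b(B)}\kappa(G/B)/T_G.
\end{equation}
Likewise, the two-component spanning subgraphs with core $B$ correspond to the two-component spanning forests of $G/B$.

For a function $f$ on $V$ write $f(W)=\sum_{x\in W}f(x)$. Let $\cE(\varphi)=\sum_e|\nabla_e\varphi|^2$, where the sum is over the edges of $G$.

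\begin{lemma}\label{lem:var}
For every $f$,
\[ \sum_W f(W)^2w(W)=\EE_\mu\sup_\varphi\big(2\langle f,\varphi\rangle-\cE(\varphi)\big), \]
where $\varphi$ ranges over functions that vanish off $V$ and are constant on each cluster of $A^\circ$. In particular, the left side is at most $\langle f,gf\rangle$.
\end{lemma}

\begin{proof}
Consider the two-component spanning forests of $G/B$, and let $W$ be the component avoiding $s$. By the matrix-tree theorem, the sum of $f(W)^2$ over these forests is $\kappa(G/B)$ times the Green form of $f$ on $G/B$. By Dirichlet's principle, that form is the displayed supremum. Multiply by $v^{b(B)}/T_G$ and sum over $B$.
\end{proof}

Taking $f=1$ gives $\chi_L(y)\le\chi_L(1)$. Taking $f=\delta_o$ gives $\sum_{W\ni o}w(W)\le g(o,o)\le C$.

\begin{lemma}\label{lem:radius}
For all $y\ge1$, $o\in V$ and integers $r\ge2$, the sum of $w(W)$ over sets $W\ni o$ that reach distance $r$ from $o$ is at most $C(\log r)^2/r$.
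\end{lemma}

\begin{proof}
Fix an ordering of the set $S$ of sites of $V$ at distance $r$ from $o$. Give weight $v^{b(A)}$ to each two-component spanning subgraph $A$ that separates $o$ from $s$, and let $W$ be the component of $o$. Given the core $B$, the rest of $A$ is a uniform spanning tree of $G/B$ with $o$ and $s$ identified.

Reveal the tree paths from the points of $S$ in order, and stop at the first one that ends at $o$. Such a path exists exactly when $W$ meets $S$. Let $\gamma$ be its set of vertices in $G/B$. By Wilson's algorithm, the conditional expected number of edges from $\gamma$ to the complement of $W$ is an effective conductance in $G/B$: that between $\gamma$ and the union of $s$ with the earlier paths.

This conductance is at least the capacity in $\Z^3$ of a connected set of diameter $r$. That capacity is at least $cr/\log r$, because the uniform measure on $r$ points lying in distinct parallel coordinate planes has Green energy at most $C(\log r)/r$.

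Adding one of these edges to $A$ gives a connected subgraph $A'$ of the same weight. In $A'$ the new edge is a bridge separating $o$ from $s$. Given $A'$, list all such bridges in order as $e_1,e_2,\dots$. Let $U_1\subset U_2\subset\cdots$ be their sides containing $o$, and put $U_0=\emptyset$. The edge $e_i$ can be the added edge only if the first point of $S\cap U_i$ lies outside $U_{i-1}$.

For a uniformly random ordering of $S$, the expected number of such $i$ is
\[ \sum_{i:\,S\cap U_i\ne\emptyset}\frac{|S\cap U_i|-|S\cap U_{i-1}|}{|S\cap U_i|}\le1+\log|S|. \]
Therefore $(cr/\log r)\sum_W T_WT_{G-W}\le(1+\log|S|)\,T_G$, where the sum is over the sets $W$ in the statement.
\end{proof}

\section{A Gaussian bound}\label{sec:gauss}

\begin{lemma}\label{lem:gauss}
For $y>1$, $t>0$ and nonzero $f$,
\[ \sum_{W:\,|f(W)|\ge t}w(W)\ \le\ \frac{y-1}{y^{\,t^2/\langle f,gf\rangle}-1}. \]
\end{lemma}

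\begin{proof}
Let $H$ be a multigraph with a root $s$ and a function $f$ on its vertices. When vertices are merged, their values of $f$ are added. For a two-component spanning subgraph, $W$ denotes the component avoiding $s$. Let $\kappa_f(H)$ be the sum of $f(W)^2$ over two-component spanning forests, and put
\[ c(H)=\kappa(H)/\kappa_f(H) \]
when the denominator is positive. For a family $\cF$ of edge sets, let $[\cF]=\sum_{A\in\cF}v^{|A|}$, and let $\cF^\uparrow$ be the family of supersets of its members.

We claim the following. If $\cF$ is a nonempty family of two-component spanning subgraphs of $H$, all with $|f(W)|\ge t$, then
\begin{equation}\label{eq:up}
[\cF^\uparrow]\ge y^{\,t^2c(H)}[\cF].
\end{equation}
Note that $\kappa_f(H)>0$ under this hypothesis.

If $H$ has two vertices, joined by $N$ edges, then $t^2c(H)\le N$ and $[\cF^\uparrow]\ge y^N[\cF]$. For larger $H$ we use induction on the number of edges.

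Let $p_e$ be the probability that $e\in A$, when $A\in\cF$ is chosen with weight $v^{|A|}$. Let $q_e$ be the probability that $e$ belongs to a two-component forest chosen with weight $f(W)^2$. Summing over edges that are not loops gives
\[ \sum_e p_e\ge|V(H)|-2=\sum_e q_e>0. \]
So some such edge has $p_e\ge q_e$ and $p_e>0$. A member of $\cF$ containing $e$ has a spanning forest containing $e$, so also $q_e>0$.

Both $\kappa$ and $\kappa_f$ satisfy deletion and contraction. If $q_e<1$, it follows that
\[ c(H)=q_e\,c(H/e)+(1-q_e)\,c(H-e). \]
Moreover $c(H/e)\ge c(H-e)$, by Dirichlet's principle for $1/c$. If $q_e=1$, then $\kappa_f(H-e)=0$, so $H-e$ is disconnected and $c(H)=c(H/e)$. In that case $p_e=1$, and the terms involving $H-e$ below are absent.

Split $\cF$ according to whether $e$ is present. This gives a family on $H/e$ and a family on $H-e$. By induction and convexity,
\begin{align*}
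\frac{[\cF^\uparrow]}{[\cF]}&\ge p_e\,y^{t^2c(H/e)}+(1-p_e)\,y^{t^2c(H-e)}\\
&\ge y^{t^2(p_ec(H/e)+(1-p_e)c(H-e))}\ \ge\ y^{t^2c(H)}.
\end{align*}
This proves \eqref{eq:up}.

Now take $H=G$, so that $c(G)=1/\langle f,gf\rangle$. Let $\cF$ consist of all two-component spanning subgraphs with $|f(W)|\ge t$. Every member of $\cF^\uparrow$ either belongs to $\cF$ or is connected. Hence $(y^{t^2c(G)}-1)[\cF]\le v^{|V|}T_G$. Since $[\cF]=v^{|V|-1}T_G\sum_{|f(W)|\ge t}w(W)$, the lemma follows.
\end{proof}

\section{Sparse subgraphs}\label{sec:sparse}

Fix an integer $K\ge3$, and put
\[ R=L^{1/K},\qquad \ell_k=R^k. \]
In this section and the next, $J\ge1$ is a fixed integer. We take $L$ large in terms of $K$ and $J$, and constants may depend on both.

Let $\Lambda=[-L-1,L+1]^3\cap\Z^3$, with all its nearest-neighbor edges. Each edge of $G$ is an edge of $\Lambda$. A cycle of $G$ is either a lattice cycle or a lattice path with both ends in $\Lambda\setminus V$. The diameter of an edge set is the diameter of its set of endpoints in $\Lambda$.

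For $A\subset E(G)$, let $\Cyc(A)$ be the cycle space of $A$ modulo $2$. Consider the cycles in $A$ of diameter less than $\ell_k$. Let $S_k(A)$ be their span and $A_k$ their union. Thus $A_0=\emptyset$ and $A_{K+1}=A^\circ$.

For $0\le k\le K$ and $x\in\Lambda$, the \emph{window} $D_k(x)$ is the set of edges of $G$ with both ends within distance $\ell_{k+3}$ of $x$. For a window $D$ of level $k$, define
\[ j_k(A,D)=\text{the dimension of the image of }\Cyc(A\cap D)\text{ in }\Cyc(A)/S_k(A). \]
Call $A$ \emph{$J$-sparse} if $j_k(A,D)\le J$ for all $k$ and all windows $D$ of level $k$. Write $\cS(J)$ for the family of $J$-sparse sets. These notions depend only on the core of $A$.

We will use the following consequence of $J$-sparseness twice.
\begin{quote}
$(*)$ For $0\le k\le K$ and $x\in\Lambda$, there are no $J+1$ edge-disjoint cycles in $A$ of diameter less than $\ell_{k+1}$, each containing an edge of $A_{k+1}\setminus A_k$ within distance $\ell_{k+3}/2$ of $x$.
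\end{quote}
Indeed, such cycles would lie in $D_k(x)$. Every nonempty sum of them would contain an edge outside $A_k$, so they would be independent modulo $S_k(A)$.

\begin{lemma}\label{lem:edge}
Adding or deleting one edge takes $\cS(J)$ into $\cS(3J)$. Deleting one edge lowers each $j_k(A,D)$ by at most $1$.
\end{lemma}

\begin{proof}
Adding an edge raises $\dim\Cyc(A\cap D)$ by at most $1$ and can only enlarge $S_k(A)$. So it raises $j_k$ by at most $1$. This also proves the second assertion.

Deleting an edge $e$ raises $j_k$ by at most $\dim S_k(A)/S_k(A-e)$. This is zero for $k=0$. For $k\ge1$, the quotient is spanned by the cycles through $e$ of diameter less than $\ell_k$. These lie in one window of level $k-1$, so they span at most $J$ dimensions modulo $S_{k-1}(A)$.

The image of $S_{k-1}(A)$ in the quotient has dimension at most $1$. To see this, note that the sum of two cycles through $e$ of diameter less than $\ell_{k-1}$ belongs to $S_k(A-e)$. Hence $j_k(A-e,D)\le2J+1$.
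\end{proof}

Contracting the cycles of a sparse subgraph barely changes distances.

\begin{lemma}\label{lem:paths}
Let $A\in\cS(J)$ and $0\le k\le K$. Let $\varphi$ be $1$-Lipschitz on $\Lambda$, and let $\gamma$ be a lattice path in $\Lambda$ from $x$ to $z$. Then
\[ |\varphi(x)-\varphi(z)|\le\sum_{e\in\gamma\setminus A_k}\big(|\nabla_e\varphi|+R^{-1/2}\big)+\ell_{k+1}. \]
In particular, every cluster of $A_k$ has diameter at most $\ell_{k+1}$.
\end{lemma}

\begin{proof}
We prove the inequality by induction on $k$, with $\delta_k=64Jk/R$ in place of $R^{-1/2}$. The case $k=0$ is the triangle inequality.

To pass from $k$ to $k+1$, cut $\gamma$ into consecutive pieces. Each piece ends when it first reaches distance at least $\ell_{k+2}/2$ from its starting point. An incomplete piece at the end changes $\varphi$ by at most $\ell_{k+2}$.

Let $\gamma'$ be a complete piece. Choose a maximal family of its edges in $A_{k+1}\setminus A_k$ that are at mutual distances greater than $2\ell_{k+1}$. By $(*)$ there are at most $J$ of them. So the edges of $\gamma'$ in $A_{k+1}\setminus A_k$ are covered by $J$ balls of diameter at most $8\ell_{k+1}$.

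Follow $\gamma'$, and on meeting one of these balls, jump to the last vertex of $\gamma'$ in that ball. This makes at most $J$ jumps. It leaves at most $J+1$ subpaths, none of which has an edge in $A_{k+1}\setminus A_k$. By the induction hypothesis, the change of $\varphi$ along $\gamma'$ is at most
\[ \sum_{e\in\gamma'\setminus A_{k+1}}\big(|\nabla_e\varphi|+\delta_k\big)+(9J+1)\ell_{k+1}. \]

Apply this to the distance from the start of $\gamma'$. Since $\delta_k$ and $J/R$ are small, the number $n$ of edges in $\gamma'\setminus A_{k+1}$ is at least $\ell_{k+2}/4$. Hence $(9J+1)\ell_{k+1}\le64Jn/R$, and this term can be absorbed by replacing $\delta_k$ with $\delta_{k+1}$. Summing over the pieces completes the induction.
\end{proof}

\section{Long cycles}\label{sec:long}

For a cycle $\omega$ in a connected multigraph $H$, put
\[ q_H(\omega)=\kappa(H/\omega)/\kappa(H). \]
For any $e\in\omega$, this is the probability that a uniform spanning tree contains $\omega-e$. It follows that
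\begin{equation}\label{eq:trivial}
\sum_{\omega\ni e}q_H(\omega)\le1.
\end{equation}
The probability $q_H(\omega)$ is a product of effective resistances. So Rayleigh's principle gives
\begin{equation}\label{eq:rayleigh}
q_{H'}(\omega)\le q_H(\omega)
\end{equation}
whenever $H'$ is obtained from $H$ by merging vertices and $\omega$ is a cycle in both.

\begin{lemma}\label{lem:count}
Let $A\in\cS(J)$, let $3\le k\le K$, let $D$ be a window of level $k$, and put $\rho=\ell_k/\sqrt R$. Let $\Gamma$ be obtained from $\Lambda$ by contracting each cluster of $A_{k-2}$. Let $\Gamma_*$ be obtained from $\Gamma$ by merging an arbitrary nonempty set of vertices into one vertex $*$. Then each of the following is at most $CR^{10}\ell_k$:
\begin{enumerate}
\item[(a)] the sum of $q_\Gamma(\omega)$ over cycles $\omega\subset D$ of $\Gamma$ with diameter at least $\rho$;
\item[(b)] the sum of $q_{\Gamma_*}(\omega)$ over cycles $\omega\subset D$ of $\Gamma_*$ that pass through $*$ and have diameter at least $\rho$.
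\end{enumerate}
\end{lemma}

\begin{proof}
Cover the endpoints of $D$ by at most $CR^{21/2}$ boxes $Q$ of diameter at most $\rho/10$. Let $X_Q$ be the set of vertices of $\Gamma$ that meet $Q$. Let $Y_Q$ be the set of those containing a site at distance at least $\rho/3$ from $Q$.

Let $d(z)$ be the least number of edges outside $A_{k-2}$ on a lattice path from $Q$ to $z$. The function $\min(1,10d/\rho)$ is well defined on $\Gamma$ and vanishes on $X_Q$. By Lemma~\ref{lem:paths}, it equals $1$ at all sites at distance at least $\rho/4$ from $Q$. Its energy is therefore at most $C\rho$, and the effective conductance in $\Gamma$ satisfies
\[ \cond(X_Q,Y_Q)\le C\rho. \]
It suffices to bound each of the two sums by $C\sum_Q\cond(X_Q,Y_Q)$.

For (b), orient $\omega$. Its first edge leads from a site of $*$, lying in some box $Q$, to a vertex $u$. By Wilson's algorithm, $q_{\Gamma_*}(\omega)$ is the probability that the loop-erased walk from $u$ to $*$ is the rest of $\omega$. On this event the walk visits $Y_Q$ before $*$. Let $X\subset X_Q$ consist of the vertices merged into $*$. Summing over first edges that start in $Q$ gives at most $\cond(X,Y_Q)\le\cond(X_Q,Y_Q)$.

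For (a), attach a new root to $\Gamma$ by a single edge, and run Wilson's algorithm. The expected number of times that a given oriented cycle is popped is a ratio \cite[Theorem~13 and its proof]{GJL}. The numerator is the number of choices of one outgoing edge at each nonroot vertex for which this is the only cycle. The denominator is $\kappa(\Gamma)$.

For $\omega$, the numerator counts spanning trees after $\omega$ and the root are merged. The conductance between $\omega$ and the root is at most $1$, so the ratio is at least $q_\Gamma(\omega)$. It remains to bound the expected number of erased cycles in $D$ of diameter at least $\rho$.

Each such erased cycle starts and ends in some $X_Q$ and visits $Y_Q$. Call a segment of a walk a \emph{passage} if it goes from $X_Q$ to $Y_Q$ and meets neither set in between. Erasing the cycle reduces the number of passages by at least one, and no erasure increases it. So the number of these cycles is at most the number of passages made by the walks.

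The expected number of steps that Wilson's algorithm takes from a vertex $x$ is $\deg(x)$ times the effective resistance from $x$ to the root. This resistance is at most $C$, since resistances in a three-dimensional lattice cube are bounded and contraction only lowers them. By the Markov property, the expected number of passages is at most $C\cond(X_Q,Y_Q)$.
\end{proof}

The next lemma is the main step. It shows that each long cycle in a sparse subgraph costs a factor of about $vL$, however many short cycles are present.

\begin{lemma}\label{lem:remove}
Let $v>0$. For every level $k$, every window $D$ of level $k$, and every $i\ge1$,
\[ \mu\big(\cS(J)\cap\{j_k(A,D)\ge i\}\big)\le vR^{25}L\cdot\mu\big(\cS(3J)\cap\{j_k(A,D)\ge i-1\}\big). \]
\end{lemma}

\begin{proof}
Let $B$ be the core of a subgraph in the event on the left. It contains a cycle $\omega_0\subset D$ of diameter at least $\ell_k$. We will choose an edge $e\in\omega_0$ and put $B'=(B-e)^\circ$ and $H=G/B'$.

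Every cycle of $B$ through an edge of $B\setminus B'$ passes through $e$. These edges belong to $\omega_0$ and form a single cycle $\omega$ in $H$. By \eqref{eq:core},
\[ \mu(A^\circ=B)=v\,q_H(\omega)\,\mu(A^\circ=B'). \]
By Lemma~\ref{lem:edge}, $B'\in\cS(3J)$ and $j_k(B',D)\ge i-1$. So it is enough to choose $e$ in such a way that, for each $B'$, the resulting cycles $\omega$ satisfy
\begin{equation}\label{eq:goal}
\sum_\omega q_H(\omega)\le R^{25}\ell_k.
\end{equation}
For $k\le2$ any choice works, by \eqref{eq:trivial} and $|D|\le CR^{15}$. Suppose that $k\ge3$, and put $m=k-2$ and $\rho=\ell_k/\sqrt R$.

\smallskip
\emph{Choice of the edge.} Take a lattice subpath $\gamma$ of $\omega_0$, starting at a site $x$ and stopped when it first reaches distance at least $\ell_k/2$ from $x$. Let $F$ be the set of edges of $B\setminus B_m$ that touch a cluster of $B_m$ meeting $\gamma$. By Lemma~\ref{lem:paths}, $F$ is nonempty and lies within distance $\ell_k$ of $x$.

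Let $p$ be the linear map that restricts an element of $\Cyc(B)$ to $F$. It vanishes on $S_m(B)$. For $m\le h\le K$, every cycle of diameter less than $\ell_{h+1}$ that meets $F$ lies in $D_h(x)$. Therefore
\[ \dim p(S_{h+1}(B))\le\dim p(S_h(B))+J. \]
So the image of $p$ has dimension $n\le(K+1)J$.

Let $M$ be obtained from $B\subset E(G)$ by contracting all edges outside $F$ and discarding isolated vertices. Then $M$ is connected and bridgeless, and its cycle space has dimension $n$. Thus $\sum_{u\in M}(\deg u-2)=2n-2$, and the vertices of degree at least $3$ have total degree at most $6n$.

A cluster of $B_m$ that meets $\gamma$ and lies in $V$ is a vertex of $M$. Call it \emph{plain} if its degree in $M$ is $2$. Every other cluster on $\gamma$ belongs to a vertex of $M$ of degree at least $3$, or to the one vertex containing $s$. So $\gamma$ passes through clusters that are not plain at most $3n+1$ times.

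Remove these passages from $\gamma$, together with its initial and final segments in $B_m$. Each removed part has diameter at most $\ell_{k-1}$, and at most $3n+2$ subpaths remain. One of them, $\gamma_0$, has diameter at least
\[ \frac{\ell_k/2-(3n+3)\ell_{k-1}}{3n+2}\ \ge\ \rho. \]
Choose $e\in\gamma_0\cap F$. Since $e$ lies on no cycle of diameter less than $\ell_m$, we have $B'_m=B_m$.

Call a component of $B'$ in $G$ \emph{large} if it contains $s$ or an edge outside $B'_m$. Consecutive edges of $\gamma_0\cap F$ meet at vertices of degree $2$ in $M$. So all these edges belong to $\omega$, and the plain clusters between them are components of $B'$. We conclude that $\omega$ has a segment of diameter at least $\rho$, none of whose interior vertices is large.

\smallskip
\emph{The count.} Fix $B'$. We first show that at most $R^7$ large components touch $D$. Each one that avoids $s$ contains an edge outside $B'_m$ within distance $2\ell_{k+3}$ of the center of $D$. This edge belongs to $B'_{h+1}\setminus B'_h$ for some $h\ge m$. It therefore lies on a cycle of diameter less than $\ell_{h+1}$ in the same component. Cover the region by $CR^6$ balls of radius $\ell_{m+3}/2$, and apply $(*)$ for each ball and each $h$. This gives at most $CR^6+1\le R^7$ components.

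Let $\Gamma$ be obtained from $\Lambda$ by contracting the clusters of $B'_m$. Apart from loops, $H$ is obtained from $\Gamma$ by merging vertices. A cycle $\omega$ with no large vertex is also a cycle of $\Gamma$. By \eqref{eq:rayleigh} and Lemma~\ref{lem:count}(a), applied to $B'\in\cS(3J)$, these cycles contribute at most $CR^{10}\ell_k$ to \eqref{eq:goal}.

For any other $\omega$, extend the long segment in both directions until it meets large vertices $U$ and $U'$, which may coincide. Call the extended segment $\sigma$. The rest of $\omega$ is a path $\pi$ from $U'$ to $U$, and
\[ q_H(\omega)=\frac{\kappa(H/\pi)}{\kappa(H)}\,q_{H/\pi}(\sigma). \]
Fix $U$, $U'$ and $\pi$. Form $\Gamma_*$ by merging those vertices of $\Gamma$ that make up $U$, $U'$ and the other vertices of $\pi$. Then $\sigma$ is a cycle of $\Gamma_*$ through $*$. By \eqref{eq:rayleigh} and Lemma~\ref{lem:count}(b), the sum of $q_{H/\pi}(\sigma)$ over $\sigma$ is at most $CR^{10}\ell_k$.

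The first factor is the probability that $\pi$ is the path from $U'$ to $U$ in a uniform spanning tree of $H$. Its sum over $\pi$ is at most $1$. There are at most $R^{14}$ choices of $(U,U')$, so these cycles contribute at most $CR^{24}\ell_k$. This proves \eqref{eq:goal}.
\end{proof}

Lemma~\ref{lem:remove} says nothing about subgraphs that are far from sparse. To exclude them we use a spectral gap.

The complements of connected spanning subgraphs are the independent sets of a matroid on $N=|E(G)|$ elements. By \cite{ALOV3,BH}, their measure can be lifted to a homogeneous strongly log-concave distribution of degree $N$; the lift is written out in \cite[\S3.1]{CGZZ}. The down-up walk for such a distribution has spectral gap at least $1/N$ \cite[Theorem~1.1]{ALOV2}. One step of this walk changes at most two edges of $A$. Applying the Poincar\'e inequality to an indicator function gives, for every $v>0$ and every family $\cF$,
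\begin{equation}\label{eq:gap}
\mu(\cF)\big(1-\mu(\cF)\big)\le N\,\mu(\partial\cF).
\end{equation}
Here $\partial\cF$ consists of the subgraphs outside $\cF$ that differ from a member of $\cF$ in at most two edges.

\begin{lemma}\label{lem:sparse}
Let $0<\epsilon<1$, and fix integers $K\ge50/\epsilon$ and $J\ge16/\epsilon$. Uniformly in $0\le v\le L^{-1-\epsilon}$,
\[ \mu\big(A\in\cS(J)\text{ and }A^\circ=A_{K-2}\big)\ge1-CL^{-\epsilon/2}. \]
\end{lemma}

\begin{proof}
The case $v=0$ is trivial. Otherwise $vR^{25}L\le L^{-\epsilon/2}$. By Lemma~\ref{lem:edge}, every subgraph in $\partial\cS(J)$ belongs to $\cS(9J)$. It also has $j_k(A,D)>J$ for one of at most $(K+1)|\Lambda|$ windows.

Apply Lemma~\ref{lem:remove} $J$ times, tripling the sparseness parameter each time. With \eqref{eq:gap} this gives
\[ \mu(\cS(J))\big(1-\mu(\cS(J))\big)\le CL^6L^{-J\epsilon/2}\le CL^{-2}. \]
For fixed $L$, the probability $\mu(\cS(J))$ is continuous in $v$. It equals $1$ at $v=0$, because trees are sparse. The last bound prevents it from taking the value $1/2$. Hence $\mu(\cS(J))\ge1-2CL^{-2}$ throughout the range.

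A window $D$ of level $K-2$ contains every edge of $G$. By Lemma~\ref{lem:remove} with $i=1$, the probability that $A\in\cS(J)$ and $j_{K-2}(A,D)\ge1$ is at most $L^{-\epsilon/2}$. When $j_{K-2}(A,D)=0$, we have $\Cyc(A)=S_{K-2}(A)$, and so $A^\circ=A_{K-2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $\varphi=g1$, extended by zero to $\Lambda$. Then
\[ \langle1,\varphi\rangle=\cE(\varphi)=|V|\chi_L(1), \]
and this quantity is of order $L^5$. Comparison with the functions $((L+1)^2-x_i^2)/2$ shows that $\varphi\le L+1$ next to the boundary. The maximum principle, applied to differences of $\varphi$, then gives $|\nabla_e\varphi|\le L+1$ on every edge. So $\varphi$ is Lipschitz with constant $\lambda=3(L+1)$.

For part (i), we may assume $\epsilon<1$. Take $K$ and $J$ as in Lemma~\ref{lem:sparse}, and suppose that the event in that lemma occurs. By Lemma~\ref{lem:paths}, every cluster of the core has diameter at most $\ell_{K-1}=L^{1-1/K}$. This proves the second assertion of (i).

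Give each edge of the core length $0$, and every other edge $e$ of $\Lambda$ length $|\nabla_e\varphi|+\lambda R^{-1/2}$. Let $d$ be the resulting path distance, and put
\[ \psi(x)=\min_{z\in\Lambda}\big(\varphi(z)+d(z,x)\big). \]
Then $0\le\psi\le\varphi$, so $\psi$ vanishes off $V$. It is constant on each cluster of the core, and
\[ |\nabla_e\psi|\le|\nabla_e\varphi|+\lambda R^{-1/2}. \]
Lemma~\ref{lem:paths}, applied to $\varphi/\lambda$ with $k=K-2$, gives $\psi\ge\varphi-\lambda L/R$. Therefore
\[ 2\langle1,\psi\rangle-\cE(\psi)\ge|V|\chi_L(1)-CR^{-1/2}L^5. \]
The supremum in Lemma~\ref{lem:var} is always nonnegative. Combining that lemma with \eqref{eq:chi} and Lemma~\ref{lem:sparse}, we obtain
\[ 1\ge\frac{\chi_L(y)}{\chi_L(1)}\ge\big(1-CL^{-\epsilon/2}\big)\big(1-CR^{-1/2}\big), \]
and the right side tends to $1$.

For part (ii), put $\theta=(\log L)^{-4}$, and split the sum \eqref{eq:chi} at $|W|=\theta|V|$. A set of at least $n$ sites containing $o$ reaches distance $\lfloor n^{1/3}/4\rfloor$ from $o$. So Lemmas~\ref{lem:var} and~\ref{lem:radius} give
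\[ \sum_{W\ni o,\ |W|\ge n}w(W)\le Cn^{-1/3}\log^2L. \]
Summing over $n\le\theta|V|$ and averaging over $o$, the small waves contribute to $\chi_L(y)$ at most
\[ C\theta^{2/3}L^2\log^2L=CL^2(\log L)^{-2/3}. \]

For the large waves, apply Lemma~\ref{lem:gauss} with $f=1$ and $t=\theta|V|$. The exponent $u=t^2/\langle1,g1\rangle$ is at least $cL/(\log L)^8$. Since $u\ge1$, the function $(y-1)/(y^u-1)$ is decreasing in $y$. Its value at $y=1+(\log L)^{10}/L$ is at most $\exp(-c\log^2L)$. So the large waves contribute at most $|V|\exp(-c\log^2L)$. Both contributions are $o(L^2)$, which proves Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Proposition~\ref{prop:radius}]
Write $\eta'$ for the result of adding a particle to $\eta$ at the origin and stabilizing. Let $\cF$ be the set of recurrent $\eta$ whose avalanche reaches distance $r$. If $\eta\notin\cF$, no particle is lost, so $|\eta'|=|\eta|+1$. Since $\eta\mapsto\eta'$ is a bijection,
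\[ 1-\pi_y(r)=\frac1y\sum_{\eta\notin\cF}\frac{y^{|\eta'|}}Z=\frac1y\Big(1-\sum_{\eta\in\cF}\frac{y^{|\eta'|}}Z\Big). \]
For $\eta\in\cF$, let $W_j$ be the last wave that reaches distance $r$. No particle is lost after it, so $|\eta'|=|\eta_j|$. By Lemmas~\ref{lem:waves} and~\ref{lem:radius}, the last sum is at most $C(\log r)^2/r$.
\end{proof}

\section{Concluding remarks}

The main problem left open is the lower bound $\pi_1(r)\ge r^{-1-o(1)}$. Proposition~\ref{prop:radius} gives this order near the edge of the window, and Theorem~\ref{thm:main} shows that the wave susceptibility there is still critical. Our estimates treat one wave at a time, however. They do not exclude that at $y=1$ the large waves are concentrated in rare avalanches, each containing polynomially many of them.

We expect that $\chi_L(y)$ is of order $\min\{L,(y-1)^{-1}\}^2$ for all $1\le y\le2$. Proving this would require removing the factor $L^{-\epsilon}$ in part (i), and a bound on long thin waves stronger than Lemma~\ref{lem:radius}.

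The range $y<1$ is equally natural for sandpiles, since it describes densities below the stationary one. Lemma~\ref{lem:waves} holds there without change. But the weights $v^{b(A)}$ are no longer positive, and we do not know whether the window has the same width on that side.

\end{document}
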